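\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amsthm,amssymb}
\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Defn}[Thm]{Definition}
\newtheorem{Expl}[Thm]{Example}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\ZZ}{\mathbf{Z}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Coker}{Coker}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\NL}{NL}
\DeclareMathOperator{\tr}{tr}

\title{On non-commutative deformation algebras on a projective Calabi-Yau threefold}
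\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We will classify the finite dimensional non-commutative deformation algebras of simple collections with vanishing Euler form on an arbitrary smooth projective Calabi-Yau threefold.
They are the finite dimensional Jacobi algebras of symmetric quivers over the smallest algebraically closed field of definition of the threefold.
In particular, the contraction algebra of every smooth threefold flop over $\bar{\QQ}$ is the base ring of a relative spherical object on every such threefold.
\end{abstract}

\maketitle

\section{introduction}

We shall study which algebras arise from non-commutative (NC) deformations of sheaves on a fixed projective Calabi-Yau threefold.
A set of coherent sheaves $\{F_i\}_{i=1}^r$ is a {\em simple collection} if $\dim \Hom(F_i,F_j)=\delta_{ij}$.
Following Laudal \cite{La} and Donovan and Wemyss \cite{DW1}, Kawamata \cite{Ka} constructed its versal deformation $F_R$ over an $r$-pointed algebra $R$, which we call the {\em deformation algebra}.
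On a Calabi-Yau threefold, he obtained a relative spherical object, hence a derived autoequivalence, when $R$ is finite dimensional and every $F_i$ has a non-zero map to $F_R$.
His examples come from birational contractions.
One would like to know which $R$ exist on a given threefold, for instance on a quintic, which has no such contraction.

Let $X$ be a smooth complex projective threefold with $\omega_X \cong \OO_X$ and $H^1(\OO_X)=0$.
There are two restrictions on a finite dimensional $R$.
First, it is the Jacobi algebra of a quiver with potential $(Q,W)$.
Second, it is defined over the smallest algebraically closed subfield $\Bbbk \subset \CC$ over which $X$ is defined.
The quiver is {\em symmetric}, i.e., it has as many arrows from $i$ to $j$ as from $j$ to $i$, if and only if $\chi(F_i,F_j)=0$ for all $i,j$.
This is automatic for $r=1$ and for sheaves supported on curves.

We will prove that there is no other restriction in the symmetric case:
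{\em every finite dimensional Jacobi algebra of a symmetric quiver with potential over $\Bbbk$ is the deformation algebra of a simple collection of vector bundles on $X$, and is the base ring of a relative spherical object}.
The potential itself is realized, so the corresponding $3$-Calabi-Yau category is a full subcategory of $D^b(\mathrm{coh}(X))$.
If the Jacobi algebra is infinite dimensional, we realize the quiver exactly and the potential up to any given order.
Thus the list of algebras does not depend on the geometry of $X$, but only on $\Bbbk$, and it determines $\Bbbk$.

In the earlier realization results known to us, the variety is chosen to suit the algebra.
Brown and Wemyss \cite{BW} classify the contraction algebras of smooth flops of one curve, and realize them by rational curves in non-compact threefolds.
Vakil \cite{Va} proved that many moduli spaces have arbitrary singularities, up to smooth factors.
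Thomas \cite{Th} found a bundle on a particular projective Calabi-Yau threefold whose moduli space is a non-reduced point.
Here $X$ is given in advance and no additional variable is allowed.
We also have to control the commutator terms of the potential and the arrows between different sheaves, which the moduli spaces of the $F_i$ do not detect.

We correct the potential degree by degree, and remove unwanted variables by attaching rigid objects which act as Lagrange multipliers.
The first rigid objects come from Voisin's theorem on Noether-Lefschetz loci \cite{V1}.
They are dense, but we need rigid objects at prescribed algebraic points.
We obtain them by ruler constructions in the manner of von Staudt and Mn\"ev (cf. \cite{Va}).
The idea that algebraic data can be made rigid goes back to Belyi \cite{Be}; see also \cite{Pa}.

In \S 2, we calculate potentials of cones.
In \S 3, we describe the Noether-Lefschetz locus of a nodal curve whose components have different multiplicities (Proposition~\ref{nodal}).
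In \S 4, we prove that every $\Bbbk$-point of $X$ is a base point of a smooth Noether-Lefschetz locus (Theorem~\ref{belyi}).
We use this to construct spherical sheaves through given points in \S 5, and to remove variables from a potential in \S 6.
The main results (Theorem~\ref{main} and Corollary~\ref{class}) and some examples are in \S 7.

We fix a volume form $\Omega$ and a very ample line bundle $\OO(1)$ of class $L$.
A {\em surface of degree $e$} is a member of $|\OO(e)|$.
We often use $H^1(\OO(m))=H^2(\OO(m))=0$ for all $m$.

\section{potentials of collections}

In this section the base field is any algebraically closed subfield of $\CC$ over which $X$ is defined.

A {\em potential} on a finite quiver $Q$ is a formal linear combination $W$ of cycles of length at least $3$, taken up to rotation.
Its {\em order} is the least length that occurs, and $W_d$ is its part of degree $d$.
The {\em Jacobi algebra} $\Jac(Q,W)$ is the quotient of the completed path algebra by the closed ideal generated by the cyclic derivatives of $W$.
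We identify potentials which differ by a formal change of variables fixing the vertices (\cite{DWZ}).

For objects $F_1,\dots,F_r$ of $D^b(\mathrm{coh}(X))$, we call $\Ext^1(F_i,F_j)$ the {\em block} $(i,j)$.
Linear coordinates on it are called {\em variables}.
They are the arrows from $i$ to $j$ in the quiver of the collection.
We use the following standard facts.

\begin{itemize}
\item[(P1)] The form $\Omega$ determines a minimal cyclic $A_\infty$-structure on the spaces $\Hom^*(F_i,F_j)$, unique up to cyclic isomorphism (\cite{KS1}~\S 10, \cite{AT}~\S 2).
The series $\sum_n \frac 1{n+1}\langle m_n(\xi,\dots,\xi),\xi\rangle$ in the variables is the {\em potential of the collection}.
It is unchanged by tensoring with a line bundle, and changes only by a sign under a shift.

\item[(P2)] Suppose that the $F_i$ are twisted complexes $(B_i,a_i)$.
We substitute $a+\xi$ for $\xi$ in the potential of $\{B_i\}$, and restrict $\xi$ to a complement of the coboundaries.
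We then eliminate the variables of the non-degenerate quadratic part by solving their critical equations.
The result is the potential of $\{F_i\}$ (\cite{KS2}~\S 3.3, \cite{Kaj}).

\item[(P3)] For a simple collection of sheaves, the deformation algebra is the Jacobi algebra of the potential (\cite{To}~\S 6).
If $r=1$, its abelianization is the hull of the commutative deformations.
The potential determines the triangulated category generated by the collection (\cite{KS2}~\S 8).
\end{itemize}

A variable is {\em free} if it does not occur in the potential.

\begin{Lem}\label{frame}
Let $F_i$ be sheaves with $H^p(F_i(m))=0$ for $p>0$, and let $F_i'$ be the cone of a map $\phi_i:\OO(-m)^a \to F_i$.
Then there are exact sequences
\[
0 \to H_{ij} \to \Ext^1(F_i',F_j') \to \Ext^1(F_i,F_j) \to 0,
\]
\[
0 \to \Hom(F_i',F_j') \to \Hom(F_i,F_j) \oplus \End(\OO^a) \to \Hom(\OO(-m)^a,F_j) \to H_{ij} \to 0,
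\]
and the potential of $\{F_i'\}$ is that of $\{F_i\}$ with additional free variables.
\end{Lem}

\begin{proof}
We regard $F_i'$ as a twisted complex on $\OO(-m)^a[1] \oplus F_i$.
By Serre duality, $\Ext^p(F_i,\OO(-m))=0$ for $p \le 2$.
Hence the morphisms of degree one are $\Ext^1(F_i,F_j) \oplus \Hom(\OO(-m)^a,F_j)$, and no cycle passes through $\OO(-m)[1]$.
The assertions follow from (P2).
\end{proof}

The {\em class} of a sheaf means its class in $K_0(X)$.

\begin{Lem}\label{curves}
Let $F_1,\dots,F_r$ be non-zero sheaves.

(1) There is an autoequivalence which takes them to vector bundles with the same potential.

(2) If their classes are equal, then there are disjoint smooth connected curves $C_i$ of arbitrarily large degree whose ideal sheaves have equal classes and have the potential of $\{F_i\}$ with additional free variables.
The number of these in the block $(i,j)$ is $c+\delta_{ij}-\dim\Hom(F_i,F_j)$ for a constant $c$.
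\end{Lem}

\begin{proof}
(1) We replace $F_i$ by the kernel of $H^0(F_i(m)) \otimes \OO(-m) \to F_i$ for $m \gg 0$.
This is a shifted spherical twist (\cite{ST}), and it changes the potential only by a sign by Lemma~\ref{frame}.
After four such steps we have vector bundles of large rank.

(2) We may assume that the $F_i$ are bundles of rank $\rho \ge 2$.
For $m \gg 0$, a general map $\OO(-m)^{\rho-1} \to F_i$ has cokernel $I_{C_i} \otimes A$, where $A=\det F_i \otimes \OO((\rho-1)m)$ does not depend on $i$.
By Bertini's theorem the $C_i$ are smooth and disjoint.
Their degree is $c_2(F_i(m))L$.
They are connected because $H^1(F_i \otimes A^{-1})=H^2(A^{-1}(-m))=0$.
Their ideal sheaves form a simple collection, and we apply Lemma~\ref{frame}.
\end{proof}

The next lemma is the rule of Lagrange multipliers.

\begin{Lem}\label{glue}
Let $E_i,P_i$ ($1 \le i \le r$) be objects such that $\Hom^p(E_i,E_j)=\Hom^p(P_i,P_j)=0$ for $p<0$ and $\Hom^p(E_i,P_j)=0$ for $p \ne 0,1$.
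Let $F_i=\Cone(a_i:E_i \to P_i)[-1]$, and define
\[
\theta^p_{ij}: \Hom^p(E_i,E_j) \oplus \Hom^p(P_i,P_j) \to \Hom^p(E_i,P_j), \qquad (\xi,\omega) \mapsto a_j\xi-\omega a_i.
\]
Assume that all $\theta^1_{ij}$ are surjective.

(1) We have $\Hom^p(F_i,F_j)=0$ for $p<0$, $\Hom(F_i,F_j)=\Ker\theta^0_{ij}$, and $\Ext^1(F_i,F_j)=\Ker\theta^1_{ij} \oplus \Coker\theta^0_{ij}$.

(2) Let $V$ be the sum of the potentials of $\{E_i\}$ and $\{P_i[-1]\}$.
Choose variables $y$ of $V$ for which the linear equations $\theta^1=0$ can be solved uniquely.
Then there is a substitution for $y$, whose linear part is this solution, such that the potential of $\{F_i\}$ is $\bar V+\Psi$ with $\Psi$ in the closure of $I^2$.
Here the bar denotes the substitution, and $I$ is the ideal generated by the $\overline{\partial V/\partial y}$.
\end{Lem}

\begin{proof}
Besides the variables of $V$, the twisted complexes have variables $\eta$ from $\Coker\theta^0$, and variables $b$ from $\Hom^2(P_j,E_i)=\Hom^1(E_i,P_j)^*$.
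A cycle containing $a$ or $\eta$ contains some $b$.
Hence the series in (P2) is
\[
V+\sum_\alpha b_\alpha t_\alpha+O(b^2),
\]
where the $t_\alpha$ do not involve $b$ and their linear parts are the components of $\theta^1$.
These are independent, so cocycles of degree one have $b=0$, and (1) follows.

We use the $t_\alpha$ as variables in place of $y$.
The substitution is defined by $t=0$.
By the chain rule, $V=\bar V+\sum t_\alpha g_\alpha+O(t^2)$ with $g_\alpha$ in the closure of $I$.
The quadratic part of the series involves only $(b,t)$ and is non-degenerate in them.
Modulo $I$, the unique solution of their critical equations is $b=t=0$.
Therefore the critical value is congruent to $\bar V$ modulo the closure of $I^2$.
\end{proof}

For example, let $E$ be a sheaf which near a point $x$ is a line bundle on a smooth surface $\{s=0\}$ through $x$.
Then $\Hom(E,\OO_x)$ and $\Ext^1(E,\OO_x)$ are one dimensional, and the higher groups vanish.
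If $\xi \in \Ext^1(E,E)$ moves the surface to $\{s+\varepsilon\sigma=0\}$, and $\tau \in T_xX=\Ext^1(\OO_x,\OO_x)$, then up to a non-zero factor
\begin{equation}\label{incidence}
\theta^1(\xi,\tau)=\sigma(x)+ds(\tau).
\end{equation}

\section{Noether-Lefschetz loci of nodal curves}

We work over $\CC$.
A {\em pair} $(S,M)$ consists of a smooth surface $S=\{s=0\}$ of some degree $e$ and a line bundle $M$ on $S$, which we also regard as a sheaf on $X$.
We have $K_S=\OO_S(e)$ and $H^1(\OO_S)=0$.
Let $\NL(S,M)$ be the germ of the subscheme of $|\OO(e)|$ where $c_1(M)$ remains of type $(1,1)$.
It is the deformation space of the sheaf $M$, so that $\Ext^1_X(M,M) \subset H^0(K_S)$.

It is also the zero scheme of the $1$-form $\sigma \mapsto \int_S c_1(M) \wedge \mathrm{Res}(\sigma\Omega/s)$.
This form is the differential of a function $f_M$, the integral of $\Omega$ over the chain swept out by a cycle dual to $c_1(M)$ (\cite{Cl}~\S 9).
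The function $f_M$ is additive in $M$.
Its Hessian is the map $H^0(K_S) \to H^2(\OO_S)$ given by contracting the Kodaira-Spencer class with $c_1(M)$.

The pair is {\em unobstructed} if $\NL(S,M)$ is smooth, and {\em rigid} if it is a reduced point.
In the latter case $M$ is a spherical object, and we call $S$ a {\em rigid surface}.

Voisin proved that, for large $e$ and general $S$, there is $\lambda \in H^{1,1}(S)$ for which the above contraction is bijective (\cite{V1}~Proposition~2).
We replace $\OO(1)$ by a power so that this holds for all $e \ge 1$.
By Green's argument (\cite{V2}~5.3.4), the rigid surfaces are then dense in every $|\OO(e)|$.

\begin{Defn}
A {\em configuration} is a nodal curve $D=\bigcup D_i \subset X$ with smooth irreducible components.
A {\em deformation} of it is a deformation of the $D_i$ in which all the nodes persist.
The first order deformations form the space $T_D$ of tuples $v_i \in H^0(N_{D_i/X})$ which {\em match} at each node $p \in D_i \cap D_j$, i.e., which have the same image in $T_pX/(T_pD_i+T_pD_j)$.
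The configuration is {\em unobstructed} if it has a smooth family of deformations with tangent space $T_D$.
\end{Defn}

We do not assume that the nodes impose independent conditions.
This is essential in \S 4.
For Hodge loci of linear combinations of cycles on hypersurfaces, compare \cite{Mo} and \cite{Kl}.

\begin{Prop}\label{nodal}
Let $D$ be a configuration, and let $n_i$ be non-zero integers such that $n_i \ne n_j$ whenever two components $D_i,D_j$ meet.
Let $S \supset D$ be a general surface of degree $e \gg 0$, and let $M=\OO_S(\sum n_iD_i)$.
Then $\sigma \in H^0(K_S)$ is tangent to $\NL(S,M)$ if and only if $\sigma|_{D_i}=ds(v_i)$ for some $(v_i) \in T_D$.

If $D$ is unobstructed, then so is $(S,M)$, and $\NL(S,M)$ consists of the surfaces containing a deformation of $D$.
\end{Prop}

\begin{proof}
The surface $S$ is smooth by Bertini's theorem.
The sequence $0 \to N_{D_i/S} \to N_{D_i/X} \to K_S|_{D_i} \to 0$ gives a map
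\[
h_i: H^0(K_S|_{D_i}) \to H^1(N_{D_i/S})=H^0(K_S|_{D_i})^*,
\]
and the Hessian is $\pm\sum n_i\langle h_i\sigma,\sigma'\rangle$ (\cite{Bl}).
This proves the ``if'' part.

Let $\sigma$ be in the kernel of the Hessian.
The map $H^0(K_S) \to H^0(K_S|_D)$ is surjective.
Hence the linear form $(n_ih_i\sigma)_i$ on $\bigoplus H^0(K_S|_{D_i})$ is a combination of the differences of the two evaluations at the nodes.
By Serre duality, $\sigma|_{D_i}=ds(v_i)$ for meromorphic normal fields $v_i$ with the following polar parts.
At a node $p$, say of $D_1$ and $D_2$, fix coordinates $(x,y,z)$, independent of $S$, in which $D_1$ and $D_2$ are the $x$- and $y$-axes and $\Omega(p)=dx \wedge dy \wedge dz$.
Then
\begin{equation}\label{poles}
\begin{split}
v_1&=\Bigl(\frac{\lambda_p}{n_1x}+O(1)\Bigr)\partial_y+(\zeta_1+O(x))\partial_z, \\
v_2&=\Bigl(\frac{\lambda_p}{n_2y}+O(1)\Bigr)\partial_x+(\zeta_2+O(y))\partial_z.
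\end{split}
\end{equation}
The two polar coefficients have the same sign because $\Omega(\partial_x,\partial_y,\partial_z)=-\Omega(\partial_y,\partial_x,\partial_z)$.
We put $\zeta_p=\zeta_1-\zeta_2$.

The space of all tuples of meromorphic fields of the form (\ref{poles}), holomorphic away from the nodes, does not depend on $S$.
For two such tuples, we apply the residue theorem to the forms $n_i\Omega(v_i,v_i',\cdot)$ on $D_i$, and obtain $\sum_p(\lambda_p\zeta_p'-\lambda_p'\zeta_p)=0$.
Thus the vectors $(\lambda_p,\zeta_p)_p$ form an isotropic subspace $\mathcal L$ of a direct sum of symplectic planes.
An isotropic subspace has zero intersection with some coordinate Lagrangian subspace.
Hence $\mathcal L$ has zero intersection with a sum of general lines, one in each plane.

Near $p$ we have $s=\text{unit} \cdot (z+txy)$ for a function $t$.
Since $e \gg 0$, the numbers $t(p)$ are general.
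The equality $ds(v_1)(p)=\sigma(p)=ds(v_2)(p)$ says that
\[
\zeta_p+t(p)\Bigl(\frac 1{n_1}-\frac 1{n_2}\Bigr)\lambda_p=0.
\]
Since $n_1 \ne n_2$, these equations define general lines.
Therefore $\lambda_p=\zeta_p=0$ for all $p$, i.e., $(v_i) \in T_D$.

If $D$ is unobstructed, the surfaces containing its deformations are parametrized by a projective bundle over a smooth base.
This bundle is immersed in $|\OO(e)|$, because $H^0(N_{D_i/S})=0$.
It lies in $\NL(S,M)$ and has the same tangent space.
\end{proof}

We note that, apart from smoothness, the generality of $S$ was used only at the nodes.
It is an open condition, and it does not involve the multiplicities of the components which meet no other component.

Conversely, an unobstructed pair can be replaced by a curve.
An {\em arrangement} consists of a configuration $B$ and finitely many unobstructed pairs $(S_a,M_a)$ on distinct surfaces.
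In a deformation of it, each $S_a$ moves in $\NL(S_a,M_a)$, $B$ is deformed, and each component of $B$ which lies on $S_a$ stays on it.
It is {\em unobstructed} if a smooth family contains all first order deformations.

\begin{Lem}\label{companion}
For an unobstructed arrangement, let $C_a \in |M_a(j)|$ be general with $j \gg 0$.
Then $B \cup \bigcup C_a$ is an unobstructed configuration.
Its deformations are obtained by deforming the arrangement and moving the $C_a$ in their linear systems.
\end{Lem}

\begin{proof}
The $C_a$ are disjoint, and $C_a$ meets only those components of $B$ which lie on $S_a$.
These intersections are transversal, and they persist in the smooth family described in the statement.

We omit the index $a$.
For $j \gg 0$ we have $H^0(K_S|_C)=H^0(K_S)$ and $H^1(N_{C/S})=H^2(\OO_S)$.
So $H^0(N_{C/X})$ is an extension of the tangent space of $\NL(S,M)$ by $H^0(N_{C/S})$.
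Let $v \in H^0(N_{C/X})$ have image $\sigma$, and let $w$ be a normal field of a component $A \subset S$.
They match if and only if $\sigma|_A-ds(w)$ vanishes on $C \cap A$.
Since $C \cdot A>K_S \cdot A$, this means that $\sigma|_A=ds(w)$.
Hence the family contains all first order deformations.
\end{proof}

\section{anchored points}

\begin{Defn}
An {\em anchor} at a point $p \in X$ is an unobstructed pair $(S,M)$ such that every member of $\NL(S,M)$ passes through $p$.
The point is {\em anchored} if, for any finite set of smooth irreducible locally closed subvarieties other than $\{p\}$, there is an anchor at $p$ which is transversal to all of them.
To be transversal to a point means to avoid it.
\end{Defn}

\begin{Lem}\label{rule}
Let $H_1,H_2,H_3$ be smooth surfaces meeting transversally at $p$, such that $H_1$ and $H_2$ are transversal everywhere.
Assume that each $H_k$ either is rigid, or is the only surface of its degree through some finite set of anchored points, none of which lies on the other two.
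Then $p$ is anchored.
\end{Lem}

\begin{proof}
Let $\Gamma=H_1 \cap H_2$, and let $A$ be the intersection of $H_3$ with a general surface of large degree through $p$.
Let $H=\{h=0\}$ be one of the $H_k$ which is not rigid, $d$ its degree, and $p_i$ the given points on it.
We take three anchors $S_i,S_i',S_i''$ at each $p_i$ and a surface $G$ of degree greater than $d$, and put
\[
B_0=H \cap G, \qquad B_i=H \cap S_i, \qquad B_i'=S_i' \cap S_i''.
\]
We do this for each such $H$, making the choices successively in general position.
These curves form a configuration with $\Gamma$ and $A$.
Its nodes are $p \in A \cap \Gamma$, the points $p_i \in B_i \cap B_i'$, and the intersections of two curves on the same $H_k$.
We add the anchors and the rigid pairs on the remaining $H_k$, and obtain an arrangement.

This arrangement has a smooth family of deformations in which the $H_k$ are fixed, the anchors move in their loci, each $B_0$ moves in its linear system on $H$, and $A$ moves in its linear system on $H_3$ subject to passing through $p$.
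We show that it contains every first order deformation $v$.

The section $dh(v_{B_0})$ extends to some $\delta \in H^0(\OO_H(d))$.
Any other component $B \subset H$ meets $B_0$ in more than $\deg\OO_B(d)$ points, so that $dh(v_B)=\delta|_B$.
Since the anchors stay on $p_i$, we have $v_{B_i'}(p_i)=0$, and $v_{B_i}(p_i)$ is tangent to $S_i$.
The curve $B_i'$ is transversal to $S_i$, so the matching condition gives $v_{B_i}(p_i)=0$.
Hence $\delta(p_i)=0$ for all $i$, and $\delta=0$ by the assumption on $H$.
Thus every curve on an $H_k$ stays on it.
It follows that $v_\Gamma=0$, and then $v_A(p)=0$.
So the arrangement is unobstructed.
By Lemma~\ref{companion} and Proposition~\ref{nodal}, we obtain an anchor $(S,M)$ at $p$, all of whose deformations contain a deformation of $A$ through $p$.

It remains to achieve transversality to a given finite set $\mathcal Y$.
The arrangement consisting only of $(S,M)$ and $A$ is unobstructed, because $H^0(N_{A/S})=0$.
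Hence we may use the configuration $A \cup C$ with $C \in |M(j)|$ to construct anchors.
If $A$, $S$ and $C$ are general, then it contains no point or curve of $\mathcal Y$ and is not tangent to a curve of $\mathcal Y$.
Moreover none of its components or nodes lies in the closure of a proper subvariety in $\mathcal Y$, unless this closure is $H_3$.
By Bertini's theorem, a general surface of large degree containing $A \cup C$ is an anchor transversal to all members of $\mathcal Y$ other than open subsets of $H_3$.

We take two such anchors $S',S''$ in general position.
They form an unobstructed arrangement with the curve $S' \cap S''$.
Lemma~\ref{companion} gives a configuration which has the same properties without the exception of $H_3$, and we apply Proposition~\ref{nodal} again.
\end{proof}

\begin{Thm}\label{belyi}
There is a smallest algebraically closed subfield $\Bbbk \subset \CC$ over which $X$ is defined, and there is a model over $\Bbbk$ all of whose $\Bbbk$-points are anchored.
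\end{Thm}

\begin{proof}
We call a smooth surface {\em anchored} if the anchored points are Zariski dense in it.
We apply Lemma~\ref{rule}, taking one or two of the surfaces to be general rigid surfaces, and obtain the following.

\begin{itemize}
\item[(a)] A rigid surface is anchored.
So is a smooth surface which is the only one of its degree through a set of anchored points.

\item[(b)] If two anchored surfaces meet in a reduced curve, the anchored points are Zariski dense in this curve.
\end{itemize}

Let $h,h'$ be equations of anchored surfaces of degree $d$ which meet in a reduced curve.
We call $f=h/h'$ a {\em pencil function}.
Let $A(f)$ be the set of $a \in \CC^*$ such that $\{h=ah'\}$ is anchored.
A form of degree $d$ vanishing on the base curve is a combination of $h$ and $h'$.
So by (a) and (b), $f(q) \in A(f)$ for all anchored points $q$ outside a proper closed subset.
In particular $A(f)$ is infinite.
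We write $A \approx A'$ if two sets differ by finitely many elements, and consider the group $G(f)=\{c \in \CC^* \mid cA(f) \approx A(f)\}$.

\vskip 1pc

{\em Step 1.}
We prove that $G(f)$ depends only on $d$, that $A(f) \approx cG(f)$ for some $c$, and that $A(f)$ contains every $a \in cG(f)$ for which $\{h=ah'\}$ is smooth.

Let $h''$ define a general rigid surface of degree $d$.
We put $A_1=A(h/h')$, $A_2=A(h'/h'')$ and $A_3=A(h''/h)$.
If $a_1a_2a_3=1$, then the surfaces $h=a_1h'$, $h'=a_2h''$ and $h''=a_3h$ belong to a pencil.
Let $\Delta$ be the closed subset of this torus where one of them is singular or the base curve is not reduced.
Outside $\Delta$, if $a_i \in A_i$ for two indices, then this holds for the third by (a) and (b).

If $\{h=ah'\}$ is smooth, then the curve $\{a_1=a\}$ is not contained in $\Delta$, by Bertini's theorem on this surface.
Hence $aA_2 \approx A_3^{-1}$ for all $a \in A_1$.
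By this and the symmetric statements, the three groups are equal to one group $G$, and $A_1$ lies in one coset of $G$.
Conversely, let $a$ be in this coset and let $\{h=ah'\}$ be smooth.
We still have $aA_2 \approx A_3^{-1}$.
So there is a point $(a,a_2,a_3) \notin \Delta$ with $a_2 \in A_2$ and $a_3 \in A_3$, and $a \in A_1$.
Finally, for another general rigid surface $\{h'''=0\}$, we have $G(h/h')=G(h'/h'')=G(h''/h''')$.
The same $h'',h'''$ serve for any two given pencil functions.

\vskip 1pc

{\em Step 2.}
We prove that $\Bbbk_d=G \cup \{0\}$ is a field.

We scale $f$ so that $1 \in A(f)$.
Then $A(f) \approx G$, and $f-1$ is again a pencil function.
Therefore $G-1 \approx cG$ for some $c$.
For all but finitely many $a \in G$, the numbers $a-1$, $a^2-1$ and $a^{-1}-1$ lie in $cG$.
By taking ratios, we obtain $-1 \in G$, and $1+a \in G$ for all but finitely many $a \in G$.
For an arbitrary $a \in G \setminus \{-1\}$, we write
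\[
1+a=(1+t)\Bigl(1+\frac{a-t}{1+t}\Bigr).
\]
Both factors lie in $G$ for all but finitely many $t \in G$.
Hence $1+a \in G$.

\vskip 1pc

{\em Step 3.}
We take a basis $t_0,\dots,t_n$ of $H^0(\OO(d))$ consisting of equations of general rigid surfaces, scaled so that $A(t_i/t_0) \approx \Bbbk_d^*$.
The anchored points outside a proper closed subset have coordinates in $\Bbbk_d$.
They are Zariski dense, so $X \subset \mathbf P^n$ is defined over $\Bbbk_d$.
For the same reason, general rigid surfaces of any degree are defined over $\Bbbk_d$ in this model.
Hence a pencil function given by two general rigid surfaces of degree $d'$ is a constant multiple of a function defined over $\Bbbk_d$.
By taking ratios of its values at anchored points, we obtain $\Bbbk_{d'} \subset \Bbbk_d$.
Thus all these fields are equal to one field $\Bbbk$.
We use the model given by $d=1$.

\vskip 1pc

{\em Step 4.}
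We prove that every smooth surface $\{h=0\}$ defined over $\Bbbk$ is anchored.

We take a general basis $t_i$ as above, defined over $\Bbbk$, and write $h=\sum c_it_i$ with $c_i \in \Bbbk^*$.
The partial sums $h_k=\sum_{i \le k}c_it_i$ define smooth surfaces, and $\{h_k=t_{k+1}=0\}$ is a smooth curve.
If $\{h_k=0\}$ is anchored, then $h_k/t_{k+1}$ is a pencil function.
Its coset is $\Bbbk^*$, because its values at general anchored points lie in $\Bbbk$.
By Step 1, $\{h_{k+1}=0\}$ is anchored, and we conclude by induction.

\vskip 1pc

{\em Step 5.}
Let $p$ be a point over the algebraic closure of $\Bbbk$.
Three general surfaces of large degree over $\Bbbk$ through the Galois orbit of $p$ are smooth and transversal.
By Step 4 and Lemma~\ref{rule}, $p$ is anchored.
A pencil function over $\Bbbk$ takes all algebraic values at such points.
So $\Bbbk$ has finite complement in its algebraic closure, and is algebraically closed.

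Let $k \subset \CC$ be any algebraically closed field of definition of $X$.
The irreducible components of the moduli space of simple sheaves are defined over $k$.
Hence the rigid surfaces are defined over $k$, and so is the common part of the deformations of any anchor.
An anchored point is an isolated point of the intersection of three such sets, so it is defined over $k$.
By taking ratios of values of a pencil function again, we obtain $\Bbbk \subset k$.
\end{proof}

From now on we fix this model and take $\Omega$ over $\Bbbk$.
A simple sheaf which is an isolated point of its moduli space is defined over $\Bbbk$.

\section{spherical sheaves through a given point}

Two objects are {\em orthogonal} if $R\Hom$ between them vanishes.
This relation is symmetric by Serre duality.
We define the {\em slope} of a pair $(S,M)$ of degree $e$ to be $(M \cdot L)/e-eL^3/2$.
If $S$ and $S'$ meet transversally in a curve $C$, then
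\[
R\Hom_X(M,M')=R\Gamma(C,M^{-1} \otimes M'(e))[-1].
\]
If the slopes are equal, this line bundle has degree $g(C)-1$.
Then $M$ and $M'$ are orthogonal if and only if it is not on the theta divisor.

We fix $\mu \in \QQ$.
An {\em elementary sheaf} is a pair of slope $\mu$ or the structure sheaf of a point.
An object is {\em built from} a set of sheaves if it lies in the triangulated category which they generate.
We denote by $D',D''$ two general intersections of two surfaces of degree one.
They are disjoint curves of degree $L^3$.

\begin{Lem}\label{dense}
Let $D$ be a disjoint union of $D'$, $D''$, a configuration and a finite set, the last two possibly empty.
Assume that $I_D(e-1)$ is globally generated.
Let $T$ be a smooth surface meeting the curves of $D$ transversally at smooth points.
Then for all $S \in |I_D(e)|$ outside a meagre set, $C=S \cap T$ is smooth, and $u=(D' \cap T)-(D'' \cap T)$ generates a dense subgroup of the real torus $\Pic^0(C)$.
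\end{Lem}

\begin{proof}
The linear system is very ample on the blowing up $\tilde T$ of $T$ at $D \cap T$, and $u$ is the restriction of a divisor $\tilde u$ on $\tilde T$ with $\tilde u^2<0$.
Since $b_1(T)=0$, the vanishing cycles span $H_1(C,\QQ) \ne 0$.
They are conjugate, and the monodromy representation is irreducible (\cite{V2}~Chapter~3).
In particular all members of a Lefschetz pencil are irreducible.

On the universal cover of the space of smooth members, $u$ is a real analytic map to a fixed torus.
The characters which are identically trivial on $u$ form a subgroup invariant under the monodromy.
If this subgroup is zero, then the assertion follows from the theorems of Baire and Kronecker.
Otherwise it has finite index, and a multiple of $\tilde u$ is trivial on all smooth members.
Its pull-back to the total space of a Lefschetz pencil is then a multiple of the fiber class.
This contradicts $\tilde u^2<0$.
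\end{proof}

In this situation the multiples of $u$ are equidistributed, uniformly under translations.
Thus, for any $n$, the following holds for all large $l$:
\begin{equation}\label{good}
\#\{1 \le k \le l \mid v+ku \in \Theta\}<l/n \quad \text{for all } v \in \Pic^{g-1}(C).
\end{equation}
For fixed $l$ and $n$, the locus where this fails in a family of smooth curves is closed analytic, because $\Pic^{g-1}$ is proper.

We say that $e \ge 3$ is {\em suitable} if $e(\mu+eL^3/2)=k_0L^3$ for an integer $k_0$.
This holds if $e$ is sufficiently divisible.

\begin{Lem}\label{seeds}
Let $e$ be suitable, and let $(T_j,M_j)$ be finitely many pairs of slope $\mu$.
Then the surfaces which carry a rigid pair of slope $\mu$ orthogonal to all $M_j$ are dense in $|\OO(e)|$ in the classical topology.
\end{Lem}

\begin{proof}
Let $\tilde U$ be the universal cover of the space of smooth surfaces $S$ of degree $e$ transversal to the $T_j$, and put $C_j=S \cap T_j$.
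We identify cohomology groups along $\tilde U$.
Let $\Lambda$ be a free subgroup of finite index in the kernel of $H^2(S,\ZZ) \to H^4(X,\QQ)$.
Let $\mathcal H \subset \tilde U \times \Lambda_{\RR}$ be the real analytic vector bundle of the $(t,\gamma)$ such that $\gamma$ is of type $(1,1)$ at $t$.
The projection $\mathcal H \to \Lambda_{\RR}$ is a local diffeomorphism exactly where the contraction with $\gamma$ is bijective.
By Voisin's theorem this is a dense open set.
So, over any given open set of surfaces, we may regard $t$ as a real analytic function of $\gamma$, homogeneous of degree zero, on a connected open cone in $\Lambda_{\RR}$.

We choose liftings $\Lambda \to H^2(S,C_j;\ZZ)$.
For $(t,\gamma) \in \mathcal H$, the image of the lifted class in $H^2(\OO_S(-C_j))$ lies in $H^1(\OO_{C_j})=H^1(C_j,\RR)$.
This defines a real analytic map $\psi_j:\mathcal H \to H^1(C_j,\RR)$, linear on the fibers.
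By the exponential sequence, if $\gamma \in \Lambda$, then $\psi_j$ represents, up to a fixed sign, the restriction to $C_j$ of the line bundle of class $\gamma$.

Let $\chi$ be a non-zero integral linear form on $H^1(C_j,\RR)$.
We claim that $\chi\psi_j$ is not a rational linear form in $\gamma$ on our cone.
Otherwise this would hold on the connected manifold $\mathcal H$.
We evaluate it at a surface containing $D' \cup D''$ as in Lemma~\ref{dense}, and at a multiple of $D'-D''$.
Then $\chi(u)$ is torsion, a contradiction.
By Euler's identity and Baire's theorem, there is therefore a point $\gamma_*$ of the cone at which none of the differentials $d(\chi\psi_j)$ is rational.

By the Lefschetz theorem, there is $\delta \in H^2(S,\ZZ)$ whose image in $H^4(X,\ZZ)$ is $k_0L^2$.
We take $n>0$ such that $\gamma_0=n(e\delta-k_0L) \in \Lambda$, and put $\Lambda'=ne\Lambda$.
A class $\gamma \in \gamma_0+\Lambda'$ in the cone is the class of $M^{ne}(-nk_0)$ for a rigid pair $(S_{t(\gamma)},M)$ of slope $\mu$.
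This pair is orthogonal to $M_j$ if $\psi_j(\gamma)$ is outside a certain divisor $\Theta_j(t(\gamma)) \subset \Pic^0(C_j)$, the image of a translate of the theta divisor under an isogeny.
These divisors form a closed family over $\tilde U$.

We choose $\gamma_m \in \gamma_0+\Lambda'$ with $\gamma_m-m\gamma_*$ bounded.
After passing to a subsequence, $\psi(\gamma_m)=(\psi_j(\gamma_m))_j$ converges to a point $y$ in the product of the tori.
For a fixed $\lambda \in \Lambda'$, the homogeneity gives
\[
t(\gamma_m+\lambda) \to t(\gamma_*), \qquad \psi(\gamma_m+\lambda) \to y+d\psi_{\gamma_*}(\lambda).
\]
The closure of $d\psi_{\gamma_*}(\Lambda')$ is a compact group, which surjects to each torus by the choice of $\gamma_*$.
The inverse images of the divisors have Haar measure zero.
Hence there is $\lambda$ such that the limit avoids all $\Theta_j(t(\gamma_*))$.
Then $\gamma_m+\lambda$ gives the required pair for large $m$.
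\end{proof}

\begin{Prop}\label{spherical}
Let $p$ be a $\Bbbk$-point, and let $\mathcal E$ be a finite set of elementary sheaves not containing $\OO_p$.
Then there is a spherical sheaf $Z$ which near $p$ is a line bundle on a smooth surface through $p$, and which is built from elementary sheaves different from $\OO_p$ and orthogonal to $\mathcal E$.
We may require that this surface is not tangent to finitely many given non-zero vectors at $p$.
\end{Prop}

\begin{proof}
By Theorem~\ref{belyi} there are two anchors at $p$ in general position.
We apply Lemma~\ref{companion} to them and their intersection, and add $D'$ and $D''$.
We obtain an unobstructed configuration $D=\bigcup D_i \cup D' \cup D''$, all of whose deformations pass through $p$.
It is transversal to the surfaces of $\mathcal E$, avoids the points of $\mathcal E$, and is smooth at $p$ and not tangent to the given vectors.

On a general $S \supset D$ of large suitable degree, we put
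\[
M_k=\OO_S\Bigl(\sum n_iD_i+(k+k_1)D'-kD''\Bigr).
\]
Here the $n_i$ are distinct non-zero multiples of $L^3$, and $k_1$ is chosen so that the slope is $\mu$.
By Proposition~\ref{nodal} and the note after it, there is a small connected manifold $Y$ of surfaces which represents $\NL(S,M_k)$ at each of its points for all large $k$.
Its members pass through $p$, avoid the points of $\mathcal E$, and are not tangent to the given vectors.
Let $m=\dim Y$ and $n=3m+\#\mathcal E+1$.

We fix a suitable $e'$, and choose the following data in general position:
a member $S \in Y$; points $x_1,\dots,x_m \in S$; and for each $a$, three surfaces $T_{a1},T_{a2},T_{a3}$ of degree $e'$ through $x_a$.
Then the evaluations at the $x_a$ are independent on $T_SY \subset H^0(K_S)$.
The $x_a$ are different from $p$ and are not on the supports of $\mathcal E$.
The $T_{ab}$ are transversal at $x_a$, and avoid $p$, the other $x_{a'}$ and the points of $\mathcal E$.
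By Lemma~\ref{dense}, we may also assume that (\ref{good}) holds, for some $l$, on the intersection of $S$ with each $T_{ab}$ and with each surface of $\mathcal E$.

All these conditions are open.
By the implicit function theorem, any small displacement of the $T_{ab}$ determines nearby points $x_a$ and a nearby $S \in Y$ through them.
So we may apply Lemma~\ref{seeds} repeatedly, and assume that the $T_{ab}$ carry rigid pairs $M_{ab}$ of slope $\mu$ which are orthogonal to $\mathcal E$ and to each other.
By (\ref{good}), the set of $k$ for which $M_k$ is not orthogonal to a given $M_{ab}$ or a given member of $\mathcal E$ has upper density at most $1/n$.
We fix a large $k$ outside these sets, and define
\[
Z=\Ker\Bigl(M_k \oplus \bigoplus_{a,b} M_{ab} \to \bigoplus_a \OO_{x_a}\Bigr),
\]
where all four maps to each $\OO_{x_a}$ are non-zero.

We apply Lemma~\ref{glue}.
By (\ref{incidence}), $\theta^1$ is a bijection between spaces of dimension $4m$.
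The incidence graph is a tree, so $\theta^0$ is surjective with one dimensional kernel.
Hence $Z$ is spherical.
\end{proof}

Whenever we use this proposition several times, we add to $\mathcal E$ the elementary sheaves already used and the other points under consideration.
Then the resulting sheaves are orthogonal to each other, and each avoids the other points.

We take three such sheaves at $p$ with independent tangent planes, and call
\[
P=\Cone(Z_1 \oplus Z_2 \oplus Z_3 \to \OO_p)
\]
a {\em pin} at $p$.
It is spherical by Lemma~\ref{glue}, and $R\Hom(E,P)=R\Hom(E,\OO_p)$ for $E \in \mathcal E$.
Thus it behaves like a point which cannot move.
We also need two points which can only move together.

\begin{Lem}\label{lever}
Let $p \ne q$ be $\Bbbk$-points with $\OO_p,\OO_q \notin \mathcal E$, and let $\alpha,\beta$ be non-zero covectors over $\Bbbk$ at $p,q$.
Then there is an object $P=\Cone(J \to \OO_p \oplus \OO_q)$ over $\Bbbk$ with the following properties.

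(1) $J$ is a sheaf built from elementary sheaves orthogonal to $\mathcal E$.

(2) $P[-1]$ is a simple sheaf, $\Ext^1(P,P)$ is spanned by one element $\omega \ne 0$, and the potential is zero.

(3) Under the map $\OO_p \oplus \OO_q \to P$, the element $\omega$ is compatible with tangent vectors $\tau_p,\tau_q$ such that $\alpha(\tau_p)=\beta(\tau_q)=1$.
They are not tangent to any surface of $\mathcal E$.
\end{Lem}

We call $P$ a {\em lever} between $p$ and $q$.

\begin{proof}
We take $Z_1,Z_2$ at $p$ whose tangent planes meet in a line which is neither in $\Ker\alpha$ nor tangent to a surface of $\mathcal E$.
Let $\tau_p$ be the vector on this line with $\alpha(\tau_p)=1$.
We define $Z_3,Z_4$ and $\tau_q$ similarly, and add the constituents of the $Z_i$ to $\mathcal E$.

Let $S=\{s=0\}$ be a surface of large suitable degree $e$ containing $D' \cup D'' \cup \{p,q\}$, and let $M=\OO_S((k+k_0)D'-kD'')$.
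By Lemma~\ref{dense} and (\ref{good}), we can choose $S$ and a large $k$ such that $S$ is smooth, $M$ is orthogonal to $\mathcal E$, and $ds(\tau_p),ds(\tau_q) \ne 0$.
For fixed $k$ these conditions are Zariski open, so we may take the data over $\Bbbk$.

Let $\sigma$ be a general section of $I_{D' \cup D''}(e)$ over $\Bbbk$ subject to
\[
\sigma(p)+ds(\tau_p)=0, \qquad \sigma(q)+ds(\tau_q)=0.
\]
Its zero curve on $S$ is reduced, and a section of $K_S$ which vanishes on this curve is a multiple of $\sigma$.
So there are $\Bbbk$-points on this curve, outside the supports of $\mathcal E$, whose evaluations are independent on $\Ext^1(M,M)$ and cut out the line spanned by $\sigma$.
We attach pins at these points to $M$ by Lemma~\ref{glue}.
The result is a simple sheaf $M'$ with one variable, equal to $M$ near $p$ and $q$.

Let $J=M' \oplus Z_1 \oplus \dots \oplus Z_4$.
By Lemma~\ref{glue} and (\ref{incidence}), $P$ is simple, and $\Ext^1(P,P)$ is spanned by $\omega=(\sigma,\tau_p,\tau_q)$.
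The surfaces $s+t\sigma=0$ contain $D' \cup D''$ and the pinned points.
They cut moving points on the curves $\mathrm{Supp}\,Z_1 \cap \mathrm{Supp}\,Z_2$ and $\mathrm{Supp}\,Z_3 \cap \mathrm{Supp}\,Z_4$.
This gives a deformation of $P$ over a smooth curve with tangent vector $\omega$.
Since there is only one variable, the potential is zero by (P3).
\end{proof}

\section{removing variables}

In this section all data are defined over $\Bbbk$.
We fix a quiver with vertices $1,\dots,r$ and arrows $z$, a potential $W(z)$, and an integer $d \ge 3$.

\begin{Defn}
An {\em approximation} is a simple collection of sheaves of equal classes, with variables $(z,y)$ and potential $W(z)+U(z,y)$, where $U$ has order at least $d$.
We require that every block has the same number of variables $y$.
\end{Defn}

We write $V=\bigoplus V_{ij}$ for the sum of the blocks, and $V^0=\bigoplus V^0_{ij}$ for the subspace $\{z=0\}$.
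Linear maps between such spaces are assumed to preserve the blocks.

By Lemma~\ref{curves}, we may replace an approximation, after adding free variables, by ideal sheaves $I_i$ of disjoint smooth connected curves $C_i$ of degree greater than $L^3$.
Let $S_i=\{s_i=0\} \supset C_i$ be smooth surfaces of degree $m \gg 0$, and let
\[
E_i=\Coker(s_i:\OO(-m) \to I_i)=\OO_{S_i}(-C_i).
\]
These pairs have a common slope, which we take as $\mu$.
By Lemma~\ref{frame}, they form an approximation with
\[
0 \to H_j \to \Ext^1(E_i,E_j) \to V_{ij} \to 0, \qquad H_j=H^0(I_j(m))/\Bbbk s_j,
\]
where $V_{ij}=\Ext^1(I_i,I_j)$.
For a point $x \in S_i \cap S_j$, the composition with $E_j \to \OO_x$ defines a linear form
\[
\epsilon^x_{ij}:\Ext^1(E_i,E_j) \to \Ext^1(E_i,\OO_x) \cong \Bbbk
\]
up to a non-zero factor.

\begin{Lem}\label{eval}
(1) If $x \notin C_i$, then the restriction of $\epsilon^x_{ij}$ to $H_j \subset H^0(E_j(m))$ is the evaluation at $x$.

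(2) If $x \in C_i$, then $\epsilon^x_{ij}$ vanishes on $H_j$.
The induced form on $V_{ij}$ is the evaluation at $x$ through an injection
\[
V_{ij} \to H^0(\omega_{C_i}) \quad (j \ne i), \qquad ds_i:V_{ii}=H^0(N_{C_i/X}) \to H^0(\OO_{C_i}(m)).
\]
\end{Lem}

\begin{proof}
We have an exact sequence
\[
\Hom(I_i,\OO_x) \to \Hom(\OO(-m),\OO_x) \xrightarrow{\ \partial\ } \Ext^1(E_i,\OO_x) \to \Ext^1(I_i,\OO_x).
\]
An element of $H_j$ is a composition $E_i \to \OO(-m)[1] \to E_j[1]$.
So $\epsilon^x_{ij}$ on $H_j$ is the evaluation followed by $\partial$.
If $x \notin C_i$, the first arrow is zero and $\partial$ is bijective.

If $x \in C_i$, then $s_i$ is a minimal generator of $I_i$ at $x$, so that $\partial=0$ and the last arrow is injective.
Hence the form is given by the composition $I_i \to I_j[1] \to \OO_x[1]$.
The sheaf $\mathcal Ext^1(I_i,I_j)$ is $\omega_{C_i}$ for $j \ne i$ and $N_{C_i/X}$ for $j=i$, and the Koszul resolution gives the stated description.
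The maps are injective because $H^1(I_j)=H^1(\OO_X)=0$ and $H^0(N_{C_i/S_i})=0$.
\end{proof}

First we impose prescribed linear equations.

\begin{Prop}\label{exact}
Given an approximation and a vertex $i$, let $\ell_j$ be linear forms on $V_{ij}$ for $1 \le j \le r$ which are non-zero on $V^0_{ij}$.
Then there are an approximation with space $V'$ and potential $W+U'$, and a linear map $\pi:V' \to V$ preserving $z$, such that the image of $\pi$ is $\{\ell_1=\dots=\ell_r=0\}$ and $U'_d=U_d \circ \pi$.
\end{Prop}

\begin{proof}
We may assume that the vertex is $1$ and that the approximation is $\{I_i\}$.
Let $\Gamma$ be a general intersection of two surfaces of degree one.
We take the $S_j$ to be general surfaces of degree $m \gg 0$ containing $\Gamma \cup C_1 \cup \dots \cup C_r$.
Let $n=h^0(\OO_\Gamma(m))+1$, and take general points $p_1,\dots,p_n \in C_1$ and $q_1,\dots,q_n \in \Gamma$.
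Since $\deg C_1>\deg\Gamma$, the restriction maps
\begin{equation}\label{onto}
H_j \to H^0(\OO_\Gamma(m)) \oplus \bigoplus_k E_j(m)|_{p_k}
\end{equation}
are surjective.

Let $P$ be a direct sum of mutually orthogonal levers between $p_k$ and $q_k$, where $\mathcal E$ contains all $E_i$.
We take maps $a_i:E_i \to P$ given by non-zero maps $a_i^x:E_i \to \OO_x$ at all these points, and put $F_i=\Cone(a_i)[-1]$.
These are sheaves of equal classes.
We normalize the linear forms by
\[
a_j^x\xi=\epsilon^x_{ij}(\xi) \cdot \tau_xa_i^x.
\]
If $w_k$ is the variable of the $k$-th lever in the block $(i,j)$, then the equation $\theta^1_{ij}=0$ reads
\begin{equation}\label{levers}
\epsilon^{p_k}_{ij}(\xi)=w_k=\epsilon^{q_k}_{ij}(\xi) \qquad (1 \le k \le n).
\end{equation}
If $i \ne 1$, then the $n$ forms $\epsilon^{p_k}_{ij}-\epsilon^{q_k}_{ij}$ are independent on $H_j$ by Lemma~\ref{eval} (1) and (\ref{onto}), for any choice of the levers and the maps.

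Let $i=1$.
The normalization depends on the levers only through the $ds_1(\tau_x)$, which we can prescribe by Lemma~\ref{lever}.
We fix these values and the maps at the $q_k$.
By changing $ds_1(\tau_{p_k})$ and the $a_j^{p_k}$ for $j \ne 1$, we can multiply the forms $\epsilon^{p_k}_{1j}$ by arbitrary non-zero constants, independently for all $j$ and $k$.

The forms $\epsilon^{q_k}_{1j}$ have rank $n-1$ on $H_j$, and the coefficients $\beta_k$ of their unique relation there are all non-zero.
Thus $\ell_j'=\sum\beta_k\epsilon^{q_k}_{1j}$ is a form on $V_{1j}$.
By Lemma~\ref{eval} (2), the $\epsilon^{p_k}_{1j}$ vanish on $H_j$.
Since $n$ is large, any $n-1$ of them span $V_{1j}^*$.
So every form on $V_{1j}$ is a combination of them with all coefficients non-zero, and we can arrange that
\[
\sum_k\beta_k\epsilon^{p_k}_{1j}=\ell_j'+\ell_j.
\]
After eliminating the $w_k$, the equations (\ref{levers}) consist of $\ell_j=0$ and $n-1$ equations which are independent on $H_j$.

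Therefore $\theta^1$ is surjective on $\{z=0\}$, and the image of its kernel in $V$ is as required.
The map $\theta^0_{ij}$ has kernel of dimension $\delta_{ij}$ and cokernel of dimension $n$.
So $\{F_i\}$ is simple, and its blocks have the same dimensions as those of $\{E_i\}$.
We apply Lemma~\ref{glue} (2), solving for variables other than $z$.
The levers have potential zero, and $W(z)$ is not affected.
The ideal $I^2$ has order at least $2d-2>d$.
This proves the assertion on $U'$.
\end{proof}

Next we remove all remaining variables by general equations.

\begin{Prop}\label{generic}
(1) Given an approximation, there is an approximation without variables $y$, whose potential $W+U'$ satisfies $U'_d=U_d \circ \pi$ for a linear map $\pi:V' \to V$ preserving $z$.

(2) Suppose that a set of loops among the $z$ does not occur in $W$.
Then there is a simple collection of sheaves whose quiver is obtained by deleting these loops, and whose potential is congruent to $W$ modulo terms of degree at least $d$.
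\end{Prop}

\begin{proof}
(1) We may assume that the approximation is $\{I_i\}$.
Let $\nu=\dim V^0_{ij}$.
We take $\nu$ general points on each $C_i$.
Then we take $m \gg 0$, put $h=h^0(I_j(m))-1$, and take $h'=h-(r-1)\nu$ general points of $X$.
Let $S_j$ be the unique member of $|I_j(m)|$ through all these points.
For each fixed $j$, an equivalent way to choose general data is to take $S_j$ general through the points on the curves, and then to take $h'$ general points on $S_j$.
In particular $S_j$ is smooth, and has general tangent planes at the points on $C_j$.

We consider the block $(i,j)$.
By Lemma~\ref{eval} (2), the $\nu$ forms at the points on $C_i$ vanish on $H_j$ and are independent on $V^0_{ij}$.
By Lemma~\ref{eval} (1), the forms at the $(r-1)\nu$ points on the other curves are independent on $H_j$.
Their common kernel in $H_j$ has dimension $h'$, and the forms at the $h'$ general points of $S_j$ are independent on it.
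Hence all these forms together are coordinates on the subspace $\{z=0\}$ of $\Ext^1(E_i,E_j)$.

Let $P$ be a direct sum of mutually orthogonal pins at all the points, and let $F_i=\Cone(E_i \to P)[-1]$ with all components non-zero.
Each $\theta^0_{ij}$ is surjective with kernel of dimension $\delta_{ij}$.
We conclude by Lemma~\ref{glue} as before.

(2) We now count the given loops among the $y$.
If there are $\lambda_i$ of them at the vertex $i$, then the above forms leave a kernel of dimension $\lambda_i$ in $\{z=0\} \subset \Ext^1(E_i,E_i) \subset H^0(K_{S_i})$.
We attach to $E_i$ further pins at $\lambda_i$ general points of $S_i$.
They are orthogonal to the other $E_j$, and the same argument applies.
\end{proof}

\section{deformation algebras and relative spherical objects}

We need one sheaf for each degree in order to supply the correction terms.

\begin{Lem}\label{source}
For every $d \ge 3$, there is a sheaf $G$ over $\Bbbk$ whose potential has order $d$, with the leading term $u^d$ for one of its variables $u$.
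\end{Lem}

\begin{proof}
First we construct a pair whose Noether-Lefschetz locus is defined by $x^{2d-1}=0$ in a smooth germ, where $x$ is a coordinate.

Let $(H,M_0)$ be a rigid pair, $p \in H$ a $\Bbbk$-point, and $A$ a smooth connected curve over $\Bbbk$ which has intersection multiplicity $d$ with $H$ at $p$.
Given a non-zero normal field $v$ of $A$, we take a general $\Bbbk$-point $q \in A$, so that $v(q) \ne 0$.
We take two anchors at $q$ whose intersection curve is not tangent to the plane spanned by $T_qA$ and $v(q)$.
The matching condition with this curve excludes $v$.
After finitely many repetitions in general position, we obtain an unobstructed arrangement in which $A$ does not move.
By Lemma~\ref{companion}, there is an unobstructed configuration $D \supset A$ whose deformations fix $A$, and whose other components are not contained in $H$ and avoid $p$.

Let $C \in |M_0(j)|$ be a general member through $p$ for $j \gg 0$.
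By Lemma~\ref{companion}, its deformations are the members of this linear system.
The curve $C \cup D$ is a configuration with $C \cap D=\{p\}$.
We take $S \supset C \cup D$ and $M$ as in Proposition~\ref{nodal}, and write $M=M_1 \otimes M_2$ for the parts given by $C$ and $D$.
The loci $N_a=\NL(S,M_a)$ are smooth, and the tangent space of $\NL(S,M)$ is $TN_1 \cap TN_2$.

The scheme $N_1 \cap N_2$ parametrizes the surfaces which contain a deformation $C^*$ of $C$ and a deformation of $D$.
We take coordinates at $p$ such that $H=\{z=0\}$ and $A=\{y=z-x^d=0\}$.
The curve $C^*$ passes through a point $(\xi,0,0)$, and $\xi$ is a coordinate on $|M_0(j)|$.
A surface near $S$ which contains $A$ has an equation $by+c(z-x^d)$ with a unit $c$, because $T_pS=\{z=0\}$.
It contains $(\xi,0,0)$ if and only if $\xi^d=0$.
The other linear conditions for containing $C^*$ are independent, because $H^0(I_D(e)) \to H^0(\OO_C(e)(-p))$ is surjective.
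Therefore $N_1 \cap N_2$ is defined by $\xi^d=0$ in a smooth germ of codimension $\mathrm{codim}\,N_1+\mathrm{codim}\,N_2-1$.

By the Morse-Bott lemma, $f_{M_a}$ is a non-degenerate quadratic form in a minimal set of equations $g_a$ of $N_a$.
So $f_M=f_{M_1}+f_{M_2}$ is a non-degenerate quadratic form in $g=(g_1,g_2)$.
The image of $dg$ is a hyperplane.
The form is non-degenerate on it, because the kernel of the Hessian of $f_M$ is $\Ker dg$.
Hence we can write $g=(g',g'')$ and $f_M=\sum(g'_i)^2+(g'')^2$, where $g'$ is a submersion and $g''$ is one function with $dg''=0$ at the origin.
On $\{g'=0\}$, the function $g''$ is a unit times $x^d$ for a coordinate $x$.
The critical equations for $g'$ give $g' \in x^d\mathfrak m$, where $\mathfrak m$ is the maximal ideal.
So the critical value is a unit times $x^{2d}$, and $\NL(S,M)$ has the required form.
We may take the pair over $\Bbbk$, because the $\Bbbk$-points of the moduli space are dense in the classical topology.

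By (P3), the abelianization of the potential of $M$ is a unit times $x^{2d}$.
We attach pins at general points of $S$ so as to cut $\Ext^1(M,M)$ down to a line on which $dx \ne 0$.
Since only one variable remains, the substitution in Lemma~\ref{glue} factors through the abelianization, and $I \subset (x^{2d-1})$.
After a change of the variable, we obtain a sheaf $G_0$ with potential $x^{2d}$.

Let $G$ be the non-trivial extension of $G_0$ by itself.
By (P2), its potential is
\[
\tr \begin{pmatrix} 0 & 1 \\ u & w \end{pmatrix}^{2d}=2u^d+\text{terms of higher degree}.
\]
It remains to rescale $u$.
\end{proof}

\begin{Thm}\label{main}
Let $X$ be a smooth complex projective threefold with $\omega_X \cong \OO_X$ and $H^1(\OO_X)=0$, and let $\Bbbk$ be its smallest algebraically closed field of definition.
Let $Q$ be a finite symmetric quiver, and let $W$ be a potential on $Q$ with coefficients in $\Bbbk$.

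(1) For every $N$, there is a simple collection of vector bundles on $X$ whose quiver is $Q$ and whose potential agrees with $W$ in degrees at most $N$.

(2) If $\Jac(Q,W)$ is finite dimensional, then there is such a collection whose potential is $W$.
\end{Thm}

\begin{proof}
(1) Let $q_{ij}$ be the number of arrows from $i$ to $j$.
For each $i<j$ we choose $q_{ij}$ general points of $X$.
Let $B_i$ be a general intersection of two surfaces of degree $m \gg 0$ through the points which belong to the index $i$.
Then $B_i$ and $B_j$ meet in $q_{ij}$ nodes.
The $\OO_{B_i}$ form a simple collection of equal classes, and its quiver $Q^+$ is obtained from $Q$ by adding loops.
We regard $W$ as a potential on $Q^+$, whose arrows we denote by $z$.

We prove by induction on $d \ge 3$ that there is a simple collection $\{E_i\}$ over $\Bbbk$ of equal classes, with quiver $Q^+$ and potential $W'$, such that $W-W'$ has order at least $d$.
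The $\OO_{B_i}$ serve for $d=3$.
Given the collection for $d$, we write
\[
(W-W')_d=\sum_{\alpha=1}^t c_\alpha z_{\alpha 1} \cdots z_{\alpha d}, \qquad c_\alpha \in \Bbbk,
\]
where the $z_{\alpha k}$ are arrows.
We may assume that $t>0$.

Let $G$ be the sheaf of Lemma~\ref{source}, with potential $U$.
By Lemma~\ref{curves} (1), we may assume that the $E_i$ and $G$ are vector bundles.
We twist $G$ so that $\Ext^p(E_i,G)=0$ for $p>0$.
Then $\Ext^p(G,E_i)=0$ for $p<3$.
The bundles $F_i=E_i \oplus G^{\oplus td}$ have equal classes, and $\dim\Hom(F_i,F_j)-\delta_{ij}$ is independent of $i$ and $j$.
Their potential is $W'(z)+\tr U(w)$, where each variable of $G$ is replaced by a matrix of variables of size $rtd$.
By Lemma~\ref{curves} (2), we obtain an approximation for $W'$ and $d$ which has this potential with additional free variables.

We index the rows and columns of the matrices by $(i,\alpha,k)$, where $i$ is a vertex and $k \in \ZZ/d$.
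We define a matrix $A(z)$ as follows.
If $z_{\alpha k}$ goes from $i$ to $j$, then the entry at $((i,\alpha,k),(j,\alpha,k+1))$ is $z_{\alpha k}$, multiplied by $c_\alpha/d$ when $k=1$.
The other entries are zero.
Then
\[
\tr A(z)^d=(W-W')_d.
\]

We consider the linear equations which say that the matrix of the variable $u$ is $A(z)$ and that the other matrices are zero.
They are independent on $\{z=0\}$, and each block has the same number of them.
So we can impose all of them by repeated use of Proposition~\ref{exact}.
Then we apply Proposition~\ref{generic} (1).
The result is a simple collection of equal classes with quiver $Q^+$, whose potential is $W'+\tr A(z)^d$ modulo terms of degree at least $d+1$.
This completes the induction.

We take $d>N$, remove the added loops by Proposition~\ref{generic} (2), and pass to vector bundles by Lemma~\ref{curves} (1).

(2) If the Jacobi ideal of $W$ contains all paths of length $n$, then any potential which agrees with $W$ in degrees at most $n+1$ is obtained from $W$ by a change of variables (\cite{HZ}~Theorem~3.16).
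So (2) follows from (1).
\end{proof}

\begin{Cor}\label{class}
Let $X$ and $\Bbbk$ be as above.
The following are equivalent for a finite dimensional $r$-pointed $\CC$-algebra $R$.

(1) $R$ is the deformation algebra of a simple collection of coherent sheaves on $X$ with $\chi(F_i,F_j)=0$ for all $i,j$.

(2) $R$ is the deformation algebra of such a collection of vector bundles.

(3) $R \cong \Jac(Q,W)$ for a symmetric quiver $Q$ and a potential $W$ with coefficients in $\Bbbk$.

In this case the versal deformation $F_R$ is an $r$-pointed relative $3$-spherical object over $R$, and
\[
a \mapsto \Cone(R\Hom(F_R,a) \otimes_R F_R \to a)
\]
is an autoequivalence of $D^b(\mathrm{coh}(X))$.
\end{Cor}

\begin{proof}
For a simple collection we have $\chi(F_i,F_j)=q_{ji}-q_{ij}$ by Serre duality.
Hence (3) implies (2) by Theorem~\ref{main}, and (2) implies (1).
Assume (1).
The commutative hull of $F_i$ is a quotient of $R$, so $F_i$ is an isolated point of its moduli space.
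Thus the $F_i$ are defined over $\Bbbk$, and so is their potential.
Then (3) follows from (P3).

We have $\dim\Hom(F_R,F_i)=1$ and $\Ext^1(F_R,F_i)=0$ by \cite{Ka}~\S\S 3--4.
Since $\chi(F_R,F_i)=0$, it follows that $\Ext^3(F_R,F_i) \ne 0$, i.e., $\Hom(F_i,F_R) \ne 0$ for all $i$.
Under this condition, the last assertions are \cite{Ka}~Theorems~6.5 and 6.6.
\end{proof}

\begin{Cor}\label{flop}
Let $Y \to Y_0$ be a flopping contraction of a smooth quasi-projective threefold, defined over $\Bbbk$, and let $C_1,\dots,C_r$ be the exceptional curves.
Then its contraction algebra is the base ring of a relative spherical object on $X$.
Moreover the triangulated category generated by the $\OO_{C_i}(-1)$ has a fully faithful exact functor to $D^b(\mathrm{coh}(X))$ which sends them to vector bundles.
\end{Cor}

\begin{proof}
The contraction algebra is the deformation algebra of $\{\OO_{C_i}(-1)\}$, and is finite dimensional (\cite{DW1}, \cite{DW2}).
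The $A_\infty$-structure of this collection is given by a quiver with potential over $\Bbbk$ (\cite{VdB}, \cite{HK}).
The quiver is symmetric because the sheaves are one dimensional.
We apply Theorem~\ref{main}, (P3) and Corollary~\ref{class}.
\end{proof}

Since $\Bbbk \supset \bar{\QQ}$, a flop defined over $\bar{\QQ}$ appears in this way on every $X$.

\begin{Expl}
Let $X$ be any smooth quintic threefold.
For each $n \ge 2$, the potential $x^{n+1}$ gives a bundle on $X$ with deformation algebra $\CC[x]/(x^n)$.
The potential $x^2y-y^4/4$ gives a bundle with the $9$-dimensional deformation algebra
\[
\CC\langle\langle x,y \rangle\rangle/(xy+yx,\ x^2-y^3),
\]
the contraction algebra of Laufer's flop (\cite{DW1}).
The quiver with two vertices and arrows $a,b$ in opposite directions, with the potential $abab$, gives two bundles with deformation algebra
\[
\begin{pmatrix} \CC+\CC t^2 & \CC t \\ \CC t & \CC+\CC t^2 \end{pmatrix} \mod t^3.
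\]
This algebra was obtained in \cite{Ka}~\S 6 from a small resolution of $xy=zw(z+w)$.
\end{Expl}

\begin{Expl}
Let $R_a$ be the Jacobi algebra of $x^3+xy^3+y^5+ay^6$ for $a \in \CC$.
These algebras are finite dimensional and pairwise non-isomorphic (\cite{BW}~\S 1).
We claim that $R_a$ is the deformation algebra of a simple sheaf on $X$ if and only if $a \in \Bbbk$.
The ``if'' part is Theorem~\ref{main}.
Conversely, if $R_a$ occurs, then it is defined over $\Bbbk$.
Hence $R_a \cong R_{g(a)}$ for all $g \in \mathrm{Aut}(\CC/\Bbbk)$, and $a \in \Bbbk$.

Therefore two projective Calabi-Yau threefolds have the same finite dimensional deformation algebras of simple sheaves if and only if they have the same field $\Bbbk$.
\end{Expl}

\begin{Rem}
(1) Some condition on $Q$ is necessary in Theorem~\ref{main}, because the rank of the matrix $(q_{ji}-q_{ij})$ is at most $2h^{1,1}(X)+2$.
We do not determine which non-symmetric quivers with potentials occur.
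Our construction uses that the sheaves have equal classes.

(2) The bundles which we construct are simple, but we do not claim that they are stable.
For infinite dimensional Jacobi algebras, we do not claim that the whole potential is realized by one collection.
\end{Rem}

\begin{thebibliography}{99}

\bibitem{AT}
Amorim, Lino; Tu, Junwu.
{\em On the Morita invariance of categorical enumerative invariants}.
arXiv:2209.02744

\bibitem{Be}
Belyi, G. V.
{\em On Galois extensions of a maximal cyclotomic field}.
Math. USSR Izv. 14 (1980), 247--256.

\bibitem{Bl}
Bloch, Spencer.
{\em Semi-regularity and de Rham cohomology}.
Invent. Math. 17 (1972), 51--66.

\bibitem{BW}
Brown, Gavin; Wemyss, Michael.
{\em The classification of smooth 3-fold flops}.
arXiv:2610.31073

\bibitem{Cl}
Clemens, Herbert.
{\em Cohomology and obstructions II: curves on K-trivial threefolds}.
arXiv:math/0206219

\bibitem{DWZ}
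Derksen, Harm; Weyman, Jerzy; Zelevinsky, Andrei.
{\em Quivers with potentials and their representations I: mutations}.
Selecta Math. 14 (2008), 59--119.

\bibitem{DW1}
Donovan, Will; Wemyss, Michael.
{\em Noncommutative deformations and flops}.
Duke Math. J. 165 (2016), 1397--1474.

\bibitem{DW2}
Donovan, Will; Wemyss, Michael.
{\em Contractions and deformations}.
arXiv:1511.00406

\bibitem{HK}
Hua, Zheng; Keller, Bernhard.
{\em Cluster categories and rational curves}.
arXiv:1810.00749

\bibitem{HZ}
Hua, Zheng; Zhou, Gui-Song.
{\em Noncommutative Mather-Yau theorem and its applications to Calabi-Yau algebras}.
arXiv:1803.06128

\bibitem{Kaj}
Kajiura, Hiroshige.
{\em Noncommutative homotopy algebras associated with open strings}.
Rev. Math. Phys. 19 (2007), 1--99.

\bibitem{Ka}
Kawamata, Yujiro.
{\em On multi-pointed non-commutative deformations and Calabi-Yau threefolds}.
Compos. Math. 154 (2018), 1815--1842.

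\bibitem{Kl}
Kloosterman, Remke.
{\em Hodge loci associated with linear subspaces intersecting in codimension one}.
arXiv:2401.10775

\bibitem{KS1}
Kontsevich, Maxim; Soibelman, Yan.
{\em Notes on $A_\infty$-algebras, $A_\infty$-categories and non-commutative geometry I}.
arXiv:math/0606241

\bibitem{KS2}
Kontsevich, Maxim; Soibelman, Yan.
{\em Stability structures, motivic Donaldson-Thomas invariants and cluster transformations}.
arXiv:0811.2435

\bibitem{La}
Laudal, O. A.
{\em Noncommutative deformations of modules}.
Homology Homotopy Appl. 4 (2002), 357--396.

\bibitem{Mo}
Movasati, Hossein.
{\em Special components of Noether-Lefschetz loci}.
arXiv:1908.04117

\bibitem{Pa}
Paranjape, Kapil.
{\em A geometric characterization of arithmetic varieties}.
Proc. Indian Acad. Sci. Math. Sci. 112 (2002), 383--391.

\bibitem{ST}
Seidel, Paul; Thomas, Richard.
{\em Braid group actions on derived categories of coherent sheaves}.
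Duke Math. J. 108 (2001), 37--108.

\bibitem{Th}
Thomas, Richard.
{\em An obstructed bundle on a Calabi-Yau 3-fold}.
arXiv:math/9903034

\bibitem{To}
Toda, Yukinobu.
{\em Moduli stacks of semistable sheaves and representations of Ext-quivers}.
arXiv:1710.01841

\bibitem{Va}
Vakil, Ravi.
{\em Murphy's law in algebraic geometry: badly-behaved deformation spaces}.
Invent. Math. 164 (2006), 569--590.

\bibitem{VdB}
Van den Bergh, Michel.
{\em Calabi-Yau algebras and superpotentials}.
arXiv:1008.0599

\bibitem{V1}
Voisin, Claire.
{\em On integral Hodge classes on uniruled or Calabi-Yau threefolds}.
Adv. Stud. Pure Math. 45 (2006), 43--73. arXiv:math/0412279

\bibitem{V2}
Voisin, Claire.
{\em Hodge theory and complex algebraic geometry II}.
Cambridge University Press, 2003.

\end{thebibliography}
\end{document}
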